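\documentclass[a4paper,10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}{Question}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{notation}{Notation}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\W{{\mathcal W}}
\def\N{{\mathcal N}}
\def\1{{\mathbf 1}}
\def\eps{\varepsilon}
\def\trns{\mathrm t}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\diag}{diag}

\begin{document}
\title{Kakeya compression on generic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
The subject of this paper is the wave equation on a typical compact Riemannian manifold of high dimension. We ask whether its $L^p$ theory is close to the Euclidean one, and we show that it is not. The starting point is a construction that Wisewell \cite{wisewell} devised for a different problem, that of Kakeya sets of parabolas.

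Let $(M,g)$ be smooth, compact, connected and without boundary, of dimension $n\geq3$, and put $P=\sqrt{-\Delta_g}$. For $2\leq p<\infty$ write $\alpha=\frac12-\frac1p$. We consider the local smoothing and Bochner--Riesz estimates
\begin{gather}
\|e^{itP}f\|_{L^p(M\times[0,T])}\lesssim\|f\|_{W^{s,p}(M)},\label{LS}\\
\sup_{R>0}\big\|(1-P^2/R^2)_+^s\big\|_{p\to p}<\infty.\label{BR}
\end{gather}
Let $s(M,p)$ be the infimum of those $s>0$ for which either \eqref{BR} holds, or \eqref{LS} holds for some $T>0$. A lower bound for $s(M,p)$ is thus a counterexample to both estimates.

In $\R^n$ the critical order is $s_0(p)=\max\{0,n\alpha-\frac12\}$. This is Sogge's local smoothing conjecture, recently proved by OpenAI \cite{openai}; see \cite{wang:expo} for an exposition. The graph of $s_0$ has its corner at $p_n=2+\frac2{n-1}$. On a manifold the corner splits into two exponents,
$$p^-(M)=\sup\{p:s(M,p)=0\},\qquad p^+(M)=\inf\{q\geq p_n:s(M,p)\leq s_0(p)\text{ for all }p\geq q\}.$$
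The largest possible value of $p^+$ is known very accurately.

\begin{thm}[Extreme metrics]\label{thm:extreme}
Every $M$ has $p^+(M)\leq2+\frac8{3n-4}$ \cite{ghlw}, and some $M$ have $p^+(M)\geq2+\frac8{3n-2}$ \cite{ms}.
\end{thm}

\noindent The precise statements in \cite{ghlw,ms} match in odd dimensions; for even dimensions see also \cite{wang:density}.

The examples of Minicozzi and Sogge \cite{ms}, and their extensions in \cite{sxx}, contain a totally geodesic submanifold of about half the dimension. A small perturbation of the metric destroys it. Indeed several papers show that generic metrics or phases behave better than the worst ones, among them \cite{sogge:nikodym,dggz,glx}. In the other direction, the best result we know of that applies to generic metrics in all dimensions is the following descendant of Bourgain's work \cite{bourgain}.

\begin{thm}[Non-constant curvature, \cite{gwz,dggz}]\label{thm:known}
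H\"ormander's conjectured estimate for an oscillatory integral operator fails for
$$p<p_n+\frac2{(n-1)(2n^2-n-2)}$$
unless the phase satisfies Bourgain's condition. The distance function of an analytic metric satisfies that condition only if the sectional curvature is constant.
\end{thm}

So the loss for a typical metric has been known only to lie between orders $n^{-3}$ and $n^{-1}$. This leaves open whether it is visible at all on the natural scale $1/n$.

\begin{que}\label{que}
Are generic manifolds asymptotically Euclidean, in the sense that $p^\pm(M)=2+\frac{2+o(1)}n$ as $n\to\infty$?
\end{que}

The answer is no for both exponents. For an open dense set of metrics on any $M$ we prove
\begin{equation}\label{main}
p^+(M)\geq2+\frac{16}{7n-6},\qquad\qquad p^-(M)\leq2+\Big\lfloor\frac{n-1}2\Big\rfloor^{-2}.
\end{equation}
By Theorem~\ref{thm:extreme}, the first inequality shows that $p^+-p_n$ is generically of order exactly $1/n$, as it is for the worst metrics. The second shows that the range of $p$ with no loss shrinks from width about $1/n$ to width $O(1/n^2)$. We do not find the exact generic values of $p^\pm$.

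Wisewell's idea, which refines that of \cite{bourgain}, is to make the centre of each curve a linear function $\omega=Wy$ of its direction. The cross-section at height $t$ then has volume $|\det(W-tI-t^2C)|$, where the matrix $C$ describes the parabolas. She chooses $W$ so that this determinant vanishes to high order, generically $2n-3$. For geodesics the corresponding scheme is
$$\begin{array}{c}\text{Jacobi determinants}\\\text{vanish to high order}\end{array}\implies
\begin{array}{c}\text{short tubes}\\\text{compress}\end{array}\implies
\begin{array}{c}\text{\eqref{LS}, \eqref{BR} and Nikodym}\\\text{estimates fail.}\end{array}$$

We first make the second implication precise. Section~\ref{sec:jacobi} describes our generic metrics. In Section~\ref{sec:geom} we use normal coordinates to compress half of the transverse directions at once, which gives the first inequality of \eqref{main} (Theorem~\ref{thm:plate} and Corollary~\ref{cor:plus}). In Section~\ref{sec:top} we use a Pontryagin class to force vanishing of order about $n^2/2$, which gives the second (Theorem~\ref{thm:order}). Both arguments also give counterexamples for the Nikodym maximal function, and both have counterparts on compact Lie groups (Proposition~\ref{prop:lie}). The proofs do not use \cite{openai} or Theorems~\ref{thm:extreme} and \ref{thm:known}.

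\subsection{The role of short tubes}
Throughout, $m=n-1$. Fix a small length $\ell>0$.

\begin{defn}[Nikodym maximal function]
Put $\N_\delta f(x)=\sup_\tau\delta^{-m}\int_\tau|f|$, where $\tau$ runs over the $\delta$-neighbourhoods of geodesic segments of length $\ell$ with midpoint $x$.
\end{defn}

\noindent The Euclidean bounds for $\|\N_\delta\|_{p\to p}$ are $\delta^{1-n/p-\eps}$ when $p\leq n$ and $\delta^{-\eps}$ when $p\geq n$.

\begin{defn}[Compression]
Let $\gamma_z$ be a smooth family of unit speed geodesics, with $z$ near $0$ in $\R^m$. The family \emph{spreads} if the derivative of $(z,t)\mapsto\gamma_z(t)$ is invertible at $(0,t_0)$ for arbitrarily small $t_0>0$.

Let $k>1$. A spreading family is a \emph{compression of type $(D,k)$} if the following holds for every small $c>0$. For all sufficiently small $\lambda>0$ there is a box $Z\subset[-c,c]^m$, with sides at least $\lambda^{k-1}$, such that the $\lambda^k$-neighbourhood $Y$ of $\{\gamma_z(t):z\in Z,\ |t|\leq\lambda\}$ satisfies
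$$|Y|\lesssim\lambda^D|Z|,$$
with a constant independent of $\lambda$.
\end{defn}

\noindent Geodesics through one point give $D=n$, so the aim is to make $D$ larger than $n$.

The next proposition is a version of the randomisation argument of \cite{fefferman,bourgain,ms}. We adapt the wave packets to the length $\lambda$, which allows a lower frequency than the usual one and so gives a better exponent.

\begin{prop}\label{prop:transfer}
Suppose that $M$ carries a compression of type $(D,k)$. Then
$$s(M,p)\geq\frac{D\alpha-\frac12}{2k-1}\quad(2\leq p<\infty),\qquad\quad
\|\N_\delta\|_{p\to p}\gtrsim\delta^{-\frac1k\left(\frac Dp-1\right)}\quad(1\leq p<\infty).$$
\end{prop}

\begin{proof}
Fix $t_0$ as in the definition, so small that $3t_0$ is less than $T$, $\ell/2$ and the injectivity radius. Then fix $c<t_0/10$ and $I=[t_0-c,t_0+c]$ so that $(z,t)\mapsto\gamma_z(t)$ is a diffeomorphism on a neighbourhood of $[-c,c]^m\times I$. Put
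$$\delta=\lambda^k,\qquad w=\delta/\lambda,\qquad N=\frac1{\delta w}=\frac1{\lambda w^2}=\lambda^{1-2k}.$$
The points $\gamma_z(t)$ with $(z,t)\in Z\times I$ fill a set of measure $\sim|Z|$, on which $\N_\delta\1_Y\gtrsim\lambda$. Hence $\|\N_\delta\|_{p\to p}\gtrsim\lambda(|Z|/|Y|)^{1/p}\gtrsim\lambda^{1-D/p}$, which is the second assertion.

For the first, choose a Schwartz function $\chi$ such that $\hat\chi$ is supported in $(t_0/4,3t_0)$ and equals $1$ on $[t_0/2,2t_0]$. Let $\Lambda=\|\chi(P-N)\|_{p\to p}$.

\smallskip\noindent\emph{(i) Either \eqref{LS} or \eqref{BR} implies $\Lambda\lesssim N^s$.}
Take $\beta\in C_c^\infty((\frac14,2))$ equal to $1$ near $1$. The kernel of $(1-\beta(P/N))\chi(P-N)$ is $O(N^{-\infty})$, so it is enough to bound $\beta(P/N)\chi(P-N)$. If \eqref{LS} holds, use
$$\chi(P-N)=\frac1{2\pi}\int\hat\chi(t)e^{-itN}e^{itP}\,dt\qquad\text{and}\qquad\|\beta(P/N)f\|_{W^{s,p}}\lesssim N^s\|f\|_p.$$
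If \eqref{BR} holds, let $G(u)=\beta(\sqrt u)\chi(N(\sqrt u-1))$. Then $\|G^{(j)}\|_1\lesssim N^{j-1}$ for integers $j\geq0$. By interpolation, the Weyl fractional derivative $H$ of $G$ of order $s+1$ has $\|H\|_1\lesssim N^s$. It vanishes for $u>4$, and the bound follows from
$$G(P^2/N^2)=\frac1{\Gamma(s+1)}\int_0^4u^sH(u)\Big(1-\frac{P^2}{N^2u}\Big)_+^s\,du.$$

\smallskip\noindent\emph{(ii) A single wave packet.}
The Hadamard parametrix and stationary phase (see \cite[\S5.1]{sogge:book}) show that, uniformly for $d(x,y)\in[t_0/2,2t_0]$, the kernel of $\chi(P-N)$ is
$$N^{m/2}e^{-iNd(x,y)}\big(b(x,y)+O(N^{-1})\big),$$
with $b$ smooth and nowhere zero. In Fermi coordinates about $\gamma_z$ define a short tube and a long tube by
$$\sigma_z=\{(t,y'):|t|\leq\lambda,\ |y'|\leq\eps\delta\}\subset Y,\qquad \tau_z=\{(t',x'):t'\in I,\ |x'|\leq\eps w\},$$
where $\eps$ is a small constant. Let $h=d\big((t',x'),(t,y')\big)-(t'-t)$. This is smooth for $t'\in I$ and small $t,x',y'$. By the first variation formula, $h$ and its gradient vanish whenever $x'=y'=0$. So $\partial_th=O(|x'|^2+|y'|^2)$ and $\partial_{y'}h=O(|x'|+|y'|)$. For $x\in\tau_z$ and $y=(t,y')\in\sigma_z$ it follows that
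$$d(x,y)=d(x,\gamma_z(0))-t+O\big(\eps^2(\lambda w^2+\delta w)\big)=d(x,\gamma_z(0))-t+O(\eps^2/N).$$
Therefore, if $\eps$ and $\lambda$ are small, the function $f_z=e^{-iNt}\1_{\sigma_z}$ satisfies
$$|\chi(P-N)f_z|\gtrsim N^{m/2}\lambda\delta^m=\lambda^{1+m/2}\quad\text{on }\tau_z.$$

\smallskip\noindent\emph{(iii) Many wave packets.}
Since the sides of $Z$ are at least $w$, a maximal $w$-separated set $Z'\subset Z$ has $\sim|Z|w^{-m}$ points. For small $\eps$ the tubes $\tau_z$, $z\in Z'$, are disjoint, so their union has measure $\sim|Z|$. Also $\sum_{Z'}|\sigma_z|\sim\lambda^{1+m}|Z|$.

By duality and complex conjugation, $\chi(P-N)$ also has norm $\Lambda$ on $L^{p'}$. Khinchin's inequality and then H\"older's give
$$\lambda^{1+m/2}|Z|^{1/p'}\lesssim\Lambda\Big\|\Big(\sum_{z\in Z'}\1_{\sigma_z}\Big)^{1/2}\Big\|_{p'}\lesssim\Lambda\,|Y|^{\alpha}\big(\lambda^{1+m}|Z|\big)^{1/2},$$
because $\frac1{p'}-\frac12=\alpha$. So $\Lambda\gtrsim\lambda^{1/2}(|Z|/|Y|)^\alpha\gtrsim\lambda^{1/2-D\alpha}$. Compare this with (i) and let $\lambda\to0$.
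\end{proof}

\section{Jacobi fields on most manifolds}\label{sec:jacobi}
\begin{notation}
Let $v$ be a unit tangent vector and $\gamma$ the geodesic with $\dot\gamma(0)=v$. A parallel orthonormal frame identifies $\dot\gamma(t)^\perp$ with $\R^m$. The normal Jacobi fields are then the solutions of
\begin{equation}\label{jacobi}
J''+K(t)J=0,
\end{equation}
where $K(t)$ is the symmetric matrix of the curvature operator $R(\,\cdot\,,\dot\gamma)\dot\gamma$. They form a space of dimension $2m$. For an $m$-dimensional subspace $\W$ with basis $J_1,\dots,J_m$, put
$$\Delta_\W(t)=\det\big(J_1(t),\dots,J_m(t)\big).$$
A change of basis multiplies this by a non-zero constant.
\end{notation}

The space $\W$ plays the part of the graph of Wisewell's matrix $W$. By prescribing initial points and velocities, we can realise any basis of $\W$ as the variation fields $\partial_{z_i}\gamma_z|_{z=0}$ of a family of unit speed geodesics. This family spreads exactly when $\Delta_\W$ is non-zero at arbitrarily small positive times.

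\begin{defn}
Let $\mu$ be the largest multiplicity of an eigenvalue of $K(0)$. The \emph{defect} of $v$ is
$$r(v)=\min\{\lfloor m/2\rfloor,\ m-\mu\}.$$
We say that $v$ has \emph{finite type} if there is an $L$ such that every $\Delta_\W$ has a non-zero derivative at $0$ of some order between $0$ and $L$. A metric is \emph{generic} if some unit vector has finite type and has $\mu=1$.
\end{defn}

\noindent Finite type is a relative of the contact order conditions of \cite{dggz,glx}. A generic metric has a vector of defect $\lfloor m/2\rfloor$. To justify the word ``generic'' we first need one example of finite type. We allow complex $\W$ in order to use elimination theory afterwards.

\begin{lem}\label{lem:example}
There is a real symmetric $K_*(t)$, analytic near $0$, such that $\Delta_\W\not\equiv0$ for every $m$-dimensional complex space $\W$ of solutions of $J''+K_*J=0$.
\end{lem}

\begin{proof}
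Take real numbers $\theta_{ij}=\theta_{ji}$ which, for $i\leq j$, are linearly independent over $\Q$. Let
$$A(t)=tI+t^3\big(e^{\theta_{ij}t}\big)_{i,j}.$$
Distinct exponentials are linearly independent over $\C[t]$. Hence no non-zero polynomial on the complex symmetric matrices vanishes identically along $A(t)$.

Define $C(t)$ near $0$ by $C'=-\frac12CA''(A')^{-1}$ and $C(0)=I$. Differentiating shows that $CA'C^\trns$ is constant, and so equals $I$. Thus $E:=C'C^{-1}=-\frac12CA''C^\trns$ is symmetric, and so is $K_*:=-E'-E^2$. We have $C''=-K_*C$. Since $2C'A'+CA''=0$, we also have $(CA)''=-K_*CA$. The solutions of the Jacobi equation are therefore
$$C(t)\big(u+A(t)\eta\big),\qquad(u,\eta)\in\C^{2m}.$$

Regard $\W$ as a subspace of $\C^{2m}$, with its standard symplectic form $\omega$, and suppose that $\Delta_\W\equiv0$. By the first paragraph, $(u,\eta)\mapsto u+A\eta$ is singular on $\W$ for \emph{every} complex symmetric $A$. The kernels $\{(-A\eta,\eta)\}$ are dense among Lagrangian subspaces. So $\W$ meets every Lagrangian subspace non-trivially.

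This is impossible. Let $Q=\W\cap\W^\omega$, and write $\W=Q\oplus S$ and $\W^\omega=Q\oplus S'$. Then $S$ and $S'$ are mutually orthogonal symplectic subspaces of the same dimension, and $Q$ is Lagrangian in $(S\oplus S')^\omega$. Let $Q'$ be a Lagrangian complement of $Q$ in that space. Let $\Gamma$ be the graph of an isomorphism $S\to S'$ that reverses the sign of $\omega$. Then $Q'\oplus\Gamma$ is Lagrangian and meets $\W$ only at $0$.
\end{proof}

\begin{prop}\label{prop:generic}
The generic metrics on $M$ form an open dense set in the $C^\infty$ topology.
\end{prop}

\begin{proof}
Identify solutions of \eqref{jacobi} with their initial data. Each derivative $\Delta_\W^{(j)}(0)$ is then linear in the Pl\"ucker coordinates of $\W$ and polynomial in $K(0),\dots,K^{(j)}(0)$. The Grassmannian is compact, so finite type with a given $L$ is an open condition on the $L$-jet of $K$. So is the condition $\mu=1$. This proves openness.

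By Lemma~\ref{lem:example}, analyticity and compactness, there is an $L$ such that for $K_*$ no complex $\W$ has $\Delta_\W=O(t^{L+1})$. Call an $L$-jet of complex symmetric matrices \emph{bad} if some complex $\W$ has $\Delta_\W=O(t^{L+1})$. The complex Grassmannian is projective, so the bad jets form an algebraic set. It is proper, since it omits the jet of $K_*$. The jets for which $K(0)$ has a repeated eigenvalue also form a proper algebraic set. Real jets outside these two sets are therefore dense among real jets.

Now take any metric $g$, any unit vector $v$, and Fermi coordinates $(t,y')$ about $\gamma$. Given a real symmetric matrix polynomial $B(t)$ of degree at most $L$ with small coefficients, replace $g$ by
$$g-\psi\,\langle B(t)y',y'\rangle\,dt^2,$$
where $\psi$ is a fixed cut-off equal to $1$ near $\gamma(0)$. The metric and its first derivatives are unchanged along $\gamma$. So $\gamma$ is still a unit speed geodesic and the frame is still parallel. The only second derivatives that change along $\gamma$ are $\partial_{y_i}\partial_{y_j}g_{tt}$, and these replace $K(t)$ by $K(t)+B(t)$ near $t=0$. Hence arbitrarily small $B$ give generic metrics.
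\end{proof}

\section{Geometric methods}\label{sec:geom}
If we simply linearise a family of geodesics, the quadratic errors confine us to a very small set of directions, and the exponents suffer. In this section we avoid that loss. In normal coordinates, all geodesics in a ball of radius $\lambda$ are straight up to an error $O(\lambda^3)$. So a flat plate of thickness $\lambda^3$ behaves, for a time $\lambda$, like the totally geodesic submanifolds of \cite{ms}. Every metric has such plates. The role of curvature is to pull the geodesics away from the plate afterwards. In dimension three, nearly totally geodesic surfaces already appear in \cite{ms,sogge:nikodym}.

\begin{thm}\label{thm:plate}
If some unit vector has defect $r\geq1$, then $M$ carries a compression of type $(n+r,3)$. Consequently
$$s(M,p)\geq\frac15\Big((n+r)\alpha-\frac12\Big)\qquad\text{and}\qquad p^+(M)\geq2+\frac8{4n-4-r},$$
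and the Euclidean bounds for $\N_\delta$ fail for $n-\frac r2<p<n+r$.
\end{thm}

\begin{proof}
Let $v\in T_{x_0}M$ be the vector, and write $K=K(0)$. Let $e_1,\dots,e_m$ be an orthonormal basis of $v^\perp$ consisting of eigenvectors of $K$, with eigenvalues $\kappa_1\leq\dots\leq\kappa_m$. Since $\mu\leq m-r$, we have $\kappa_i\neq\kappa_{i+m-r}$ for $1\leq i\leq r$. Since $2r\leq m$, these $r$ pairs of indices are disjoint. So the space
$$U=\operatorname{span}\{e_i+e_{i+m-r}:1\leq i\leq r\}$$
satisfies $\dim(U+KU)=2r$. Choose a subspace $V$ of dimension $m-r$ with
\begin{equation}\label{split}
U\subset V,\qquad V\oplus KU=v^\perp.
\end{equation}
Work in normal coordinates at $x_0$. For small $z=(u,\eta)\in U\times V\cong\R^m$, let $\gamma_z$ be the unit speed geodesic that starts at the point $u$ in the direction $v+\eta$.

\smallskip\noindent\emph{(i) The family spreads.}
The metric is Euclidean to first order at the origin, and $\eta\perp v$. So the variation field in the direction $(u,\eta)$ is the normal Jacobi field with initial data $(u,\eta)$. By \eqref{jacobi} it equals $C(t)u+S(t)\eta$, where
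$$C(t)=I-\tfrac12t^2K+O(t^3),\qquad S(t)=tI-\tfrac16t^3K+O(t^4).$$
For $t>0$ substitute $(u,\eta)\mapsto\big(u/t^2,\ \eta/t-u/t^3\big)$. This is an automorphism of $U\times V$, since $U\subset V$. It turns the map into
$$(u,\eta)\longmapsto\frac{tC(t)-S(t)}{t^3}\,u+\frac{S(t)}t\,\eta=-\tfrac13Ku+\eta+O\big(t(|u|+|\eta|)\big).$$
By \eqref{split} this is invertible for all small $t>0$.

\smallskip\noindent\emph{(ii) The family compresses.}
Using bases of $U$ and $V$, take
$$Z=[-\lambda,\lambda]^r\times[-c,c]^{m-r}.$$
Its sides exceed $\lambda^2$, and $|Z|\sim\lambda^r$. For $z\in Z$ and $|t|\leq\lambda$ we have $|\gamma_z(t)|\lesssim\lambda$. The Christoffel symbols are $O(|x|)$, so $\ddot\gamma_z(t)=O(\lambda)$ and
$$\gamma_z(t)=\gamma_z(0)+t\dot\gamma_z(0)+O(\lambda^3).$$
Both $\gamma_z(0)$ and $\dot\gamma_z(0)$ lie in $\R v\oplus V$, which has codimension $r$. Hence $Y$ lies within $O(\lambda^3)$ of this subspace and within $O(\lambda)$ of the origin. Therefore
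$$|Y|\lesssim\lambda^{n-r}\lambda^{3r}\sim\lambda^{n+r}|Z|.$$

\smallskip\noindent\emph{(iii) The exponents.}
Proposition~\ref{prop:transfer} now gives the bound for $s(M,p)$. That bound exceeds $s_0(p)$ when
$$\frac1{2(n+r)}<\alpha<\frac2{4n-r},$$
and $\alpha=\frac2{4n-r}$ corresponds to $p=2+\frac8{4n-4-r}$. The Nikodym exponent $\frac13(\frac{n+r}p-1)$ exceeds $\max\{0,\frac np-1\}$ when $n-\frac r2<p<n+r$.
\end{proof}

The determinant in (i) vanishes to order $m+r$. When $\mu\geq m/2$ this is $2m-\mu$, the order that Wisewell obtains for parabolas whose matrix has $\mu$ blocks in its rational canonical form.

\begin{cor}\label{cor:plus}
For a generic metric,
$$p^+(M)\geq\begin{cases}2+\dfrac{16}{7n-7}&\text{if $n$ is odd},\\[2ex]2+\dfrac{16}{7n-6}&\text{if $n$ is even}.\end{cases}$$
The bound $\|\N_\delta\|_{p\to p}\lesssim\delta^{1-n/p-\eps}$ fails for $\frac{3n+1}4<p\leq n$ if $n$ is odd, and for $\frac{3n+2}4<p\leq n$ if $n$ is even.
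\end{cor}

\begin{proof}
Take $r=\lfloor(n-1)/2\rfloor$ in Theorem~\ref{thm:plate}.
\end{proof}

Together with Theorem~\ref{thm:extreme}, this places every generic metric in the range
$$\frac{2(n-2)}{(7n-6)(n-1)}\leq p^+(M)-p_n\leq\frac{2n}{(3n-4)(n-1)}.$$
Only one vector of maximal defect was used, so the corollary holds on a set of metrics that is open even in the $C^2$ topology. In dimension three it gives $22/7$, where Theorem~\ref{thm:known} gives $40/13$.

\section{Topological methods}\label{sec:top}
\subsection{Introduction}
To bound $p^-$ we only need $s(M,p)$ to be positive. So we can afford to linearise, and all that matters is the order of vanishing.

\begin{lem}\label{lem:linear}
Let $\nu\geq1$. Suppose that along some geodesic $\Delta_\W(t)=O(|t|^\nu)$, and that $\Delta_\W$ does not vanish to infinite order at $0$. Then $M$ carries a compression of type $(\nu+1,2\nu)$.
\end{lem}

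\begin{proof}
Take a family $\gamma_z$ whose variation fields are a basis of $\W$, and let $J(t)$ be the matrix with these fields as columns. The family spreads, and in Fermi coordinates
$$\gamma_z(t)=\big(t,J(t)z\big)+O(|z|^2).$$
Put $\rho=\lambda^\nu$ and $Z=[-\rho,\rho]^m$. The sides of $Z$ are at least $\lambda^{2\nu-1}$, and the thickness of the tubes is $\lambda^{2\nu}=\rho^2$. The set $Y$ lies in $|t|\leq2\lambda$, and its slice at height $t$ lies within $O(\rho^2)$ of $J(t)Z$. If $a_1,\dots,a_m$ are the singular values of $J(t)$, which are bounded, then the slice has measure
$$\lesssim\prod_{i=1}^m(\rho a_i+\rho^2)\lesssim\rho^m\big(|\det J(t)|+\rho\big)\lesssim\lambda^\nu|Z|.$$
Integrating in $t$ gives $|Y|\lesssim\lambda^{\nu+1}|Z|$.
\end{proof}

There are $m^2$ parameters in the choice of $\W$, so one hopes for vanishing of order about $m^2$. Such problems are known in control theory as pole placement \cite{bb}. The difficulty is that the equations are non-linear and we need a \emph{real} solution. We find one by asking for double zeros.

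\subsection{Generic metrics}
The next lemma is an instance of a doubled real Schubert problem, for which existence of solutions is known from the work of Feh\'er and Matszangosz \cite{fm}. We give a direct proof of the form we need.

\begin{lem}\label{lem:double}
Let $a=\lfloor m/2\rfloor$, and let $\pi_1,\dots,\pi_{a^2}:\R^{2m}\to\R^m$ be linear maps. Then there is an $m$-dimensional subspace of $\R^{2m}$ on which every $\pi_i$ has rank at most $m-2$.
\end{lem}

\begin{proof}
Let $X$ be the Grassmannian of oriented $m$-planes in $\R^{2m}$, let $\mathcal S$ be its tautological bundle, and let $p_1\in H^4(X;\Q)$ be the first Pontryagin class of $\mathcal S$.

We first check that $p_1^{a^2}\neq0$. The rational cohomology ring of the unoriented Grassmannian $G_{2a}(\R^{4a})$ is generated by the Pontryagin classes of the tautological bundle and of its complement. The only relation is that the two total classes have product $1$ \cite{borel,sadykov}. This is also the presentation of $H^*(G_a(\C^{2a});\Q)$ by Chern classes, with $p_1$ corresponding to $c_1$. Up to sign, $c_1$ is a K\"ahler class on a manifold of complex dimension $a^2$, so $c_1^{a^2}\neq0$. Passing to the oriented double cover is injective on rational cohomology. This settles the case $m=2a$. If $m=2a+1$, adding a fixed line embeds the oriented Grassmannian of $2a$-planes in $\R^{4a}$ into $X$, and $p_1$ restricts to $p_1$.

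Next let $O_i\subset X$ be the open set of planes on which $\pi_i$ has rank at least $m-1$. For a plane in $O_i$, let $\phi$ be the matrix of $\pi_i$ in a positively oriented orthonormal basis, and let $\cof\phi$ be its cofactor matrix. We have $\cof(\phi R)=(\cof\phi)R$ for $R\in SO(m)$. So $\phi+\sqrt{-1}\cof\phi$ defines a bundle map $\mathcal S\otimes\C\to\C^m$ over $O_i$.

Write $\phi=R_1\diag(d_j)R_2$ with $R_1,R_2\in SO(m)$ and $d_j$ real. Then
$$\phi+\sqrt{-1}\cof\phi=R_1\diag\Big(d_j+\sqrt{-1}\prod_{l\neq j}d_l\Big)R_2.$$
At most one $d_j$ is zero, so this matrix is invertible. Thus $\mathcal S\otimes\C$ is trivial over $O_i$, and $p_1=-c_2(\mathcal S\otimes\C)$ lifts to $H^4(X,O_i;\Q)$.

If the sets $O_i$ covered $X$, the cup product of these lifts would lie in $H^*(X,X;\Q)=0$, and so $p_1^{a^2}$ would vanish. Hence some plane lies in none of them.
\end{proof}

\begin{thm}\label{thm:order}
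Let $\nu=2\lfloor(n-1)/2\rfloor^2$. If some unit vector has finite type, and in particular if the metric is generic, then $M$ carries a compression of type $(\nu+1,2\nu)$. Consequently
$$s(M,p)\geq\frac{(\nu+1)\alpha-\frac12}{4\nu-1}\qquad\text{and}\qquad p^-(M)\leq2+\Big\lfloor\frac{n-1}2\Big\rfloor^{-2},$$
and for every $p<\nu+1$ the norm of $\N_\delta$ on $L^p$ grows at least like a power of $1/\delta$.
\end{thm}

\begin{proof}
Work along the geodesic of a vector of finite type, and identify the normal Jacobi fields with $\R^{2m}$. For each $j\geq1$ choose $\nu/2$ distinct times $t_i\in(0,1/j)$. Apply Lemma~\ref{lem:double} to the maps $J\mapsto J(t_i)$, and call the resulting subspace $\W_j$.

The determinant and its gradient vanish at every matrix of rank at most $m-2$. So $\Delta_{\W_j}$ has at least a double zero at each $t_i$. By Rolle's theorem, its derivatives of orders $0,\dots,\nu-1$ each have a zero in $(0,1/j)$.

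Choose orthonormal bases of the $\W_j$, and pass to a subsequence along which they converge to a basis of some $\W$. Then $\Delta_{\W_j}\to\Delta_\W$ in $C^\infty([0,1])$, so $\Delta_\W(t)=O(|t|^\nu)$. By finite type it does not vanish to infinite order. Now apply Lemma~\ref{lem:linear} and Proposition~\ref{prop:transfer}. The lower bound for $s(M,p)$ is positive when $p>2+2/\nu$.
\end{proof}

Proposition~\ref{prop:generic}, Corollary~\ref{cor:plus} and Theorem~\ref{thm:order} prove \eqref{main} and answer Question~\ref{que}.

Note that Lemma~\ref{lem:double} produces a space $\W$ for every metric, even the flat one. But in flat space $\Delta_\W$ is a polynomial of degree at most $m$, so once $\nu>m$ it vanishes identically and the family does not spread. Finite type is what rules this out.

\subsection{Compact Lie groups}
On a symmetric space $K$ is constant, and no vector has finite type. Here, however, we can write down a suitable $\W$ explicitly, as Wisewell does for parabolas.

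\begin{prop}\label{prop:lie}
Let $M$ be a compact semisimple Lie group of dimension $n>3$ with a bi-invariant metric, and let $l\geq n/3$ be the number of its positive roots. Then the conclusions of Corollary~\ref{cor:plus} hold, and
$$p^-(M)\leq2+\frac2{l(l+1)}.$$
\end{prop}

\begin{proof}
We have $K=-\frac14(\operatorname{ad}v)^2$. No two positive roots are proportional. So for a generic $v$ in a Cartan subalgebra, $K$ has $l$ distinct positive eigenvalues $\kappa_i$, each of multiplicity two. Its kernel in $v^\perp$ has dimension $m-2l\leq m/2$. Since $m\geq3$, it follows that $\mu\leq\lceil m/2\rceil$. So $v$ has defect $\lfloor m/2\rfloor$, and Theorem~\ref{thm:plate} applies.

Take an eigenvector $e_i$ for each $\kappa_i$, and put $J(t)=\sum_i\sin(\sqrt{\kappa_i}\,t)e_i$. Because $K$ is constant, $J,J',\dots,J^{(l-1)}$ are all Jacobi fields. Their determinant in the span of the $e_i$ is the Wronskian of the $l$ sine functions. These functions are odd, analytic and linearly independent, so their span has a basis whose orders of vanishing at $0$ are distinct odd numbers. The Wronskian therefore vanishes to a finite order which is at least
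$$\big(1+3+\dots+(2l-1)\big)-\frac{l(l-1)}2=\frac{l(l+1)}2.$$
Repeat this with a second, independent eigenvector for each $\kappa_i$. Then add the fields $te$, with $e$ running over a basis of $\ker K$. The resulting $\Delta_\W$ vanishes to a finite order which is at least $l(l+1)$. Lemma~\ref{lem:linear} and Proposition~\ref{prop:transfer} finish the proof.
\end{proof}

\section{Final remarks}
The worst metrics restrict the Euclidean Nikodym bound to $p\leq\lceil\frac{n+1}2\rceil$ \cite{ms}. Corollary~\ref{cor:plus} shows that generic metrics lose at least half as much, in every dimension. So although the totally geodesic submanifolds of \cite{ms} are unstable, a fixed proportion of their effect survives, and it is carried by the curvature at a single point.

Two questions remain open. The first is the constant. We have shown that $n(p^+-2)$ lies asymptotically between $16/7$ and $8/3$ for generic metrics, and we do not know whether the plates of Section~\ref{sec:geom} give the true value.

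The second is whether the order $n^{-2}$ in Theorem~\ref{thm:order} is right. Counting the parameters in $\W$ suggests that Jacobi determinants cannot do better for a generic metric. But this is only a heuristic, and we have not even proved that $p^-(M)>2$ generically.

\end{document}
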